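\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}^d}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\interior}{int}

\begin{document}
\title{Limit Shapes for Gaussian and Log-Concave Points in Convex Position}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The limit shape of independent Gaussian points in $\R^d$, conditioned to be in convex position, is determined in every dimension: it is the ball of radius $\sqrt d$. A ball is also obtained for bounded beta densities and, if $d\ge4$, for all rotation invariant log-concave densities. A beta prime density is shown to have a limit shape if and only if its parameter exceeds $(d+1)/2$. In addition, for every $d\ge300$, an explicit log-concave density without a limit shape is given.
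\end{abstract}

\section{Introduction and Statement of the Main Results}

Let $f$ be a probability density on $\R^d$, where $d\ge2$, and choose $N$ independent points with density $f$. The points are in \textit{convex position} if each of them is a vertex of their convex hull. Denote the probability of this event by $p_N(f)$, and let $P_N(f)$ be the convex hull conditioned on it. We call a closed convex set the \textit{limit shape} of $f$ if $P_N(f)$ converges to it in probability as $N\to\infty$. The topology is recalled in Section~\ref{sets}. For a convex body as the limit, it gives convergence in the Hausdorff metric.

Sylvester's four-point problem concerns $p_4$ in the plane. For large $N$ and uniform distributions in the plane, B\'ar\'any found both the growth rate and the limit shape in terms of the affine perimeter $\Omega$.

\begin{teo}[\cite{barany97,barany99}]\label{planar}
Let $K\subset\R^2$ be a convex body of area one and let $f$ be the uniform density on $K$. Exactly one convex body $K_0\subset K$ has maximal affine perimeter. It is the limit shape of $f$, and
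\[
\lim_{N\to\infty}N^2p_N(f)^{1/N}=\frac{e^2}{4}\,\Omega(K_0)^3 .
\]
\end{teo}

For uniform distributions in higher dimensions, B\'ar\'any \cite{barany01} showed that $p_N^{1/N}$ has order $N^{-2/(d-1)}$. Morin \cite{morin} found an asymptotic equivalent of $p_N$ for polygons, and it was recently shown that ellipsoids maximize $p_N$ among convex bodies \cite{ellipsoids}. For the maximal affine surface area in higher dimensions, see \cite{ghsw}.

Less is known about non-uniform distributions. The problem of extending Theorem~\ref{planar} to Gaussian points in the plane was taken up by Izzo \cite{izzo}, who describes the obstacles to B\'ar\'any's method. For $N=d+2$, Gusakova and Kabluchko \cite{gusakova} computed $p_N$ for the Gaussian, beta and beta prime distributions. We determine the behavior of these distributions for large $N$ in all dimensions.

We write $B^d$ for the unit ball and $V_d$ for volume. Log-concave densities are always taken to be upper semicontinuous. If $f$ is rotation invariant, then $f(r)$ denotes its value at distance $r$ from the origin.

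\begin{teo}\label{main}
For each $d\ge2$ there is a constant $\gamma_d>0$ with the following property. Let $f$ be proportional to one of
\begin{itemize}
\item[(i)] the Gaussian density $e^{-|x|^2/2}$;
\item[(ii)] the beta density $(1-|x|^2)^\beta$ on $B^d$, with $\beta\ge0$;
\item[(iii)] the beta prime density $(1+|x|^2)^{-\beta}$, with $\beta>(d+1)/2$;
\item[(iv)] an arbitrary rotation invariant log-concave density, provided that $d\ge4$.
\end{itemize}
Let $R$ maximize $r^df(r)$. Then $RB^d$ is the limit shape of $f$, and
\[
\lim_{N\to\infty}N^{2/(d-1)}p_N(f)^{1/N}=\gamma_d\,V_d(RB^d)\,f(R).
\]
The remaining beta prime densities, those with $d/2<\beta\le(d+1)/2$, have no limit shape.
\end{teo}

In cases (i), (ii) and (iii), the value of $R^2$ is $d$, $d/(d+2\beta)$ and $d/(2\beta-d)$, respectively. The constant $\gamma_d$ is the limit for the uniform density on $B^d$. Hence $\gamma_2=2\pi^2e^2$ by Theorem~\ref{planar}. We do not compute $\gamma_d$ for $d\ge3$.

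\begin{cor}
The standard Gaussian density $f$ on $\R^d$ has limit shape $\sqrt d\,B^d$, and
\[
\lim_{N\to\infty}N^{2/(d-1)}p_N(f)^{1/N}=\frac{\gamma_d}{\Gamma(1+d/2)}\Big(\frac{d}{2e}\Big)^{d/2}.
\]
\end{cor}

The densities without a limit shape in Theorem~\ref{main} have heavy tails, so one may ask whether log-concavity is enough to guarantee a limit shape. The answer is negative, even for densities that are even in every coordinate.

\begin{teo}\label{counter}
For $d\ge300$, the log-concave density proportional to
\[
\exp\big(-\max\{|t|,\ |y|-2d\}\big),\qquad (t,y)\in\R\times\R^{d-1},
\]
has no limit shape.
\end{teo}

The bound $300$ has not been optimized. Our results do not decide whether (iv) holds for $d=2,3$, nor whether the uniform density on an arbitrary convex body has a limit shape for $d\ge3$.

Both theorems are derived from a variational principle: $P_N(f)$ concentrates near the maximizers of a weighted affine surface area. Its planar precedents are Theorem~\ref{planar} and the large deviation principle of Vershik and Zeitouni \cite{vershik} for lattice polygons. To prove it, we replicate small affine copies of a configuration along a paraboloid and transfer the result to convex hypersurfaces by a Vitali covering. This scheme was introduced for the classification of valuations by Ludwig and Reitzner \cite{ludwigreitzner}. We use it for graphs of convex functions, as in Ba\^eta \cite{baeta}.

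Section~\ref{background} contains the necessary material on convex sets, affine surface area and partition functions. The variational principle is obtained in Section~\ref{variational}, and Theorems~\ref{main} and~\ref{counter} are proved in Section~\ref{proofs}. The two local estimates behind the variational principle are proved in Appendix~\ref{appendix}.

\section{Background}\label{background}

Throughout, we set
\[
n=d-1,\qquad \alpha=\frac{d-1}{d+1},\qquad \omega_d=d\,V_d(B^d).
\]
Our general reference for convex bodies is \cite{schneider}.

\subsection{Closed Convex Sets}\label{sets}

Let $\CC$ be the space of closed convex subsets of $\R^d$, including the empty set, with Painlev\'e--Kuratowski convergence. It is compact and metrizable. Suppose that $L_k\to L$ in $\CC$. Every compact set disjoint from $L$ is eventually disjoint from $L_k$, and every compact subset of $\interior L$ is eventually contained in $\interior L_k$. If $L$ is non-empty and compact, then $L_k\to L$ in the Hausdorff metric (see \cite[Chapter 4]{rockafellar}).

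Let $L\in\CC$ have interior points. Given a boundary point, choose orthonormal coordinates whose last axis points from it into $\interior L$. Near that point, $\bd L$ is the graph of the convex function $u(x)=\min\{t\mid(x,t)\in L\}$ over an open ball in $\R^n$. We call this graph a \textit{chart}. By Aleksandrov's theorem, $u$ has a second order Taylor expansion almost everywhere. Its Hessian is denoted by $\mathrm D^2u$.

\subsection{Weighted Affine Surface Area}

Let $\kappa$ be the generalized Gaussian curvature of $\bd L$. The \textit{affine surface area measure} $\Omega(L;\cdot)$ has density $\kappa^{1/(d+1)}$ with respect to $\mathcal H^{d-1}$ on $\bd L$. In a chart it equals $(\det \mathrm D^2u)^{1/(d+1)}\dif x$. An affine map with determinant $D$ multiplies it by $|D|^\alpha$. For a non-negative Borel function $f$, define
\[
\Omega_f(L)=\int_{\bd L}f^\alpha\dif\Omega(L;\cdot),
\]
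and set $\Omega_f(L)=0$ if $L$ has no interior points. Weighted functionals of this kind are studied in \cite{blw}. The exponent $\alpha$ makes $\Omega_f$ compatible with projective maps.

\begin{lema}\label{projective}
Let $\Pi$ be a projective map defined near a convex body $K$, and suppose that $g(\Pi x)\,|\det \mathrm D\Pi(x)|=f(x)$ on $K$. Then $\Omega_g(\Pi K)=\Omega_f(K)$.
\end{lema}

\begin{proof}
Place the origin at a point where $\bd K$ is twice differentiable. Then $\Pi$ is the composition of its affine approximation at the origin with a map $x\mapsto x/(1+\langle\xi,x\rangle)$. The latter has the identity as derivative at the origin and preserves the osculating paraboloid there. Hence $\Pi$ multiplies the affine surface area element by $|\det \mathrm D\Pi|^\alpha$ almost everywhere.
\end{proof}

\subsection{Partition Functions}

For a measurable family $\mathcal A$ of finite subsets of $\R^d$ and a function $g\ge0$, put
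\[
Z_g(\mathcal A)=\sum_{k\ge0}\frac1{k!}\int_{(\R^d)^k}\mathbf 1_{\mathcal A}(\{x_1,\dots,x_k\})\prod_{i=1}^kg(x_i)\dif x_1\cdots\dif x_k .
\]
If $\mathcal A_1,\mathcal A_2,\dots$ consist of subsets of pairwise disjoint Borel sets, then the family of unions, with one member from each $\mathcal A_i$, has partition function $\prod_iZ_g(\mathcal A_i)$. Write $\mathcal A|S$ for the members of $\mathcal A$ contained in $S$. If $\mathcal A$ is closed under taking subsets, it follows that
\begin{equation}\label{subadd}
Z_g\Big(\mathcal A\,\Big|\bigcup_iS_i\Big)\le\prod_iZ_g(\mathcal A|S_i).
\end{equation}
For a constant $\lambda>0$ and an invertible affine map $\Theta$, we have $Z_\lambda(\Theta\mathcal A)=Z_{\lambda|\det\Theta|}(\mathcal A)$.

Let $\X$ be the family of finite sets in convex position. For an open set $\U\subset\CC$, let $\X(\U)$ consist of all subsets of vertex sets of polytopes that belong to $\U$. Both families are defined by open conditions on tuples of points.

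\begin{teo}[\cite{barany01}]\label{order}
Let $f$ be the uniform density on $[0,1]^d$. There are constants $c_1,c_2>0$ such that $c_1\le N^{2/n}p_N(f)^{1/N}\le c_2$ for all $N\ge1$.
\end{teo}

Since $1+2/n=1/\alpha$ and $\sum_k s^k/(k!)^{1/\alpha}\le\exp(s^\alpha/\alpha)$, there is a constant $C_d$ such that every parallelepiped $P$ satisfies
\begin{equation}\label{crude}
\log Z_\lambda(\X|P)\le C_d\,(\lambda V_d(P))^\alpha .
\end{equation}

We call a density $f$ \textit{admissible} if it is continuous or log-concave, and $f(x)=O(|x|^{-d-\eta})$ for some $\eta>0$. All densities in Theorems~\ref{main} and~\ref{counter} are admissible. Applying \eqref{subadd} and \eqref{crude} to dyadic shells gives, for $\rho\ge1$,
\begin{equation}\label{tail}
\log Z_{\lambda f}(\X)\le C_f\lambda^\alpha,\qquad
\log Z_{\lambda f}\big(\X\,\big|\,\R^d\setminus[-\rho,\rho]^d\big)\le C_f\,\rho^{-\alpha\eta}\lambda^\alpha .
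\end{equation}

\section{Variational Results}\label{variational}

In the next two propositions, $c\in[0,\infty)$ is a constant depending only on $d$. It is defined in \eqref{defc}, and the proofs are given in Appendix~\ref{appendix}.

\begin{prop}\label{upper}
Let $f$ be admissible, $L\in\CC$ and $\delta>0$. There is an open set $\U\ni L$ such that
\[
\limsup_{\lambda\to\infty}\lambda^{-\alpha}\log Z_{\lambda f}(\X(\U))\le c\,\Omega_f(L)+\delta .
\]
\end{prop}

\begin{prop}\label{lower}
Let $f$ be admissible and $L\in\CC$. For every open set $\U\ni L$,
\[
\liminf_{\lambda\to\infty}\lambda^{-\alpha}\log Z_{\lambda f}(\X(\U))\ge c\,\Omega_f(L).
\]
\end{prop}

We now pass from partition functions to a fixed number of points.

\begin{teo}\label{principle}
We have $c>0$. If $f$ is admissible, then $\Omega_f$ attains a finite positive maximum $\Omega_f^*$ on $\CC$, and
\begin{equation}\label{rate}
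\lim_{N\to\infty}N^{2/n}p_N(f)^{1/N}=e^{-1}\big(e\alpha c\,\Omega_f^*\big)^{1/\alpha}.
\end{equation}
If a closed set $\mathcal F\subset\CC$ contains no maximizer of $\Omega_f$, then the probability that $P_N(f)\in\mathcal F$ tends to zero exponentially in $N$.
\end{teo}

\begin{proof}
Put $a_k(\lambda)=\lambda^kp_k(f)/k!$ and $Z(\lambda)=Z_{\lambda f}(\X)=\sum_ka_k(\lambda)$. Suppose that $c=0$, and let $f$ be uniform on the cube. Proposition~\ref{upper} and the compactness of $\CC$ give $\log Z(\lambda)=o(\lambda^\alpha)$. On the other hand, Theorem~\ref{order} gives $a_k(\lambda)\ge(c_1\lambda k^{-1/\alpha})^k$. Taking for $k$ a small multiple of $\lambda^\alpha$ yields a contradiction. Thus $c>0$.

By Proposition~\ref{lower} and \eqref{tail}, the functional $\Omega_f$ is bounded. If $\U$ is as in Proposition~\ref{upper}, then Proposition~\ref{lower} gives $c\,\Omega_f(L')\le c\,\Omega_f(L)+\delta$ for all $L'\in\U$. So $\Omega_f$ is upper semicontinuous and attains its maximum. The maximum is positive, as a small ball shows. Using compactness again, we obtain
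\begin{equation}\label{free}
\log Z(\lambda)=(A+o(1))\lambda^\alpha,\qquad A=c\,\Omega_f^* .
\end{equation}

Define $\lambda_N$ by $\alpha A\lambda_N^\alpha=N$. We claim that
\begin{equation}\label{canonical}
\log a_N(\lambda_N)=(A+o(1))\lambda_N^\alpha .
\end{equation}
The upper bound follows from \eqref{free}. For the lower bound, let $M$ take the value $k$ with probability $a_k(\lambda)/Z(\lambda)$. By \eqref{free}, $\lambda^{-\alpha}\log\mathbb E e^{sM}\to A(e^{\alpha s}-1)$ for all real $s$. Markov's inequality then shows that $M/\lambda^\alpha\to\alpha A$ in probability.

Fix $0<\eps<1$ and take $\lambda=(1+\eps)^{1/\alpha}\lambda_N$. Since $p_{N+k}\le p_Np_k$, we have $a_{N+k}\le a_Na_k$. Hence, for large $N$,
\[
\tfrac12Z(\lambda)\le\sum_{0\le k\le2\eps N}a_{N+k}(\lambda)
\le(1+\eps)^{N/\alpha}a_N(\lambda_N)\,\eps^{-2\eps N}Z(\eps\lambda).
\]
Letting $N\to\infty$ and then $\eps\to0$ proves \eqref{canonical}. Stirling's formula turns \eqref{canonical} into \eqref{rate}.

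Finally, $c\max_{\mathcal F}\Omega_f<A'$ for some $A'<A$. Cover $\mathcal F$ by finitely many sets from Proposition~\ref{upper}. This gives
\[
a_N(\lambda_N)\,\mathbb P(P_N(f)\in\mathcal F)\le\exp(A'\lambda_N^\alpha)
\]
for large $N$, and \eqref{canonical} completes the proof.
\end{proof}

The law of $P_N(f)$ has all the symmetries of $f$. Hence we obtain the following criterion.

\begin{cor}\label{criterion}
Let $f$ be admissible. If $\Omega_f$ has exactly one maximizer, then this maximizer is the limit shape of $f$. Conversely, a limit shape of $f$ maximizes $\Omega_f$ and is invariant under every orthogonal map that preserves $f$.
\end{cor}

\section{Proofs of Theorem~\ref{main} and Theorem~\ref{counter}}\label{proofs}

We first solve the variational problem for the Cauchy weight
\[
g(x)=(1+|x|^2)^{-(d+1)/2}.
\]
Identify $\R^d$ with the hyperplane at height one in $\R^{d+1}$. Then $g\dif x$ is the central projection of spherical Lebesgue measure on the upper hemisphere. Consequently, every projective map $\Pi$ induced by a rotation of $\R^{d+1}$ satisfies
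\begin{equation}\label{cauchy}
g(\Pi x)\,|\det \mathrm D\Pi(x)|=g(x).
\end{equation}
The functional $\Omega_g$ is the spherical floating area of Besau and Werner \cite{besauwerner}. The next proof uses a centered projection, as in their work on isoperimetric inequalities \cite{besauwerner2}, and the classical combination of the H\"older and Blaschke--Santal\'o inequalities (see \cite{lutwak}).

\begin{lema}\label{cauchybound}
For every $L\in\CC$, we have $\Omega_g(L)\le\Omega_g(\sqrt d\,B^d)$.
\end{lema}

\begin{proof}
Intersecting with large balls and using monotone convergence, we may assume that $L$ is a convex body with interior points. Let $C\subset\R^{d+1}$ be the cone over $L$. Consider $\int_Ce^{-\langle v,z\rangle}\dif z$ for unit vectors $v$ in the interior of the dual cone. By Fatou's lemma, it tends to infinity at the boundary of that cone, so it has a minimum at some $v$. There, $\int_Cz\,e^{-\langle v,z\rangle}\dif z$ is parallel to $v$. This says that $v$ is the centroid of $C\cap\{\langle v,\cdot\rangle=1\}$. By \eqref{cauchy} and Lemma~\ref{projective}, we may therefore assume that $L$ has its centroid at the origin.

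Put $h(x)=\langle x,\nu(x)\rangle$, where $\nu$ is the outer unit normal of $L$. Integration over $\bd L$ with respect to $\mathcal H^{d-1}$ gives
\[
\int h=d\,V_d(L),\qquad\int\kappa\,h^{-d}\le d\,V_d(L^\circ),\qquad\int h\,|x|^{-d}=\omega_d ,
\]
where $L^\circ$ is the polar body. The inequality holds because $\kappa\dif\mathcal H^{d-1}$ is the absolutely continuous part of the Gaussian curvature measure. Let $\mu$ be the maximum of $r^dg(r)$, which is attained at $r=\sqrt d$. H\"older's inequality and the Blaschke--Santal\'o inequality $V_d(L)V_d(L^\circ)\le V_d(B^d)^2$ yield
\[
\Omega_g(L)^{d+1}\le\Big(\int\kappa\,h^{-d}\Big)\Big(\int h\Big)\Big(\int hg\Big)^{d-1}\le\omega_d^2\,(\mu\,\omega_d)^{d-1}.
\]
Thus $\Omega_g(L)\le\omega_d\mu^\alpha=\Omega_g(\sqrt d\,B^d)$.
\end{proof}

This bound carries over to every density that is touched from above by a dilate of $g$ along the optimal sphere.

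\begin{prop}\label{domination}
Let $f$ be rotation invariant and let $R>0$. Suppose that
\begin{equation}\label{dom}
f(sR)<f(R)\Big(\frac{d+1}{1+ds^2}\Big)^{(d+1)/2}\qquad\text{for all } s\ge0,\ s\ne1 .
\end{equation}
Then $RB^d$ is the only maximizer of $\Omega_f$, and $\Omega_f^*=\omega_d\,(R^df(R))^\alpha$.
\end{prop}

\begin{proof}
After a dilation and multiplication by a constant, we have $R=\sqrt d$ and $f\le g$, with equality exactly on the sphere $S=\bd(RB^d)$. By Lemma~\ref{cauchybound}, $RB^d$ is a maximizer, and for any maximizer $L$ the measure $\Omega(L;\cdot)$ is concentrated on $S$.

At a density point of $S\cap\bd L$ where $\bd L$ is twice differentiable, the two hypersurfaces have the same curvature. Hence
\[
\frac{\Omega_f(L)}{\Omega_f(RB^d)}=\frac{\mathcal H^{d-1}(S\cap\bd L)}{\mathcal H^{d-1}(S)} .
\]
The closed set $S\cap\bd L$ therefore has full measure in $S$, and so $S\subset\bd L$. It follows that $RB^d\subset L$ and that every tangent hyperplane of $S$ supports $L$. Thus $L=RB^d$.
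\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For the first assertion, it is enough to verify \eqref{dom}, by Theorem~\ref{principle} and Proposition~\ref{domination}. The constant is then $\gamma_d=(e\alpha c\,\omega_d)^{1/\alpha}/(eV_d(B^d))$.

For the uniform density on $B^d$, condition \eqref{dom} is immediate. In the other cases of (i)--(iii), we have $f(r)^{-2/(d+1)}=\varphi(r^2)$, where $\varphi$ is smooth and strictly convex on the interval where it is finite. The choice of $R$ gives $R^2\varphi'(R^2)=\frac d{d+1}\varphi(R^2)$. Comparing $\varphi$ with its tangent line at $R^2$, we get
\[
\varphi(s^2R^2)>\varphi(R^2)\,\frac{1+ds^2}{d+1}\qquad(s\ne1),
\]
which is \eqref{dom}.

In case (iv), the function $\log f(r)+d\log r$ is maximal at $R$. So $-d/R$ is a supergradient of $\log f$ at $R$, that is, $f(sR)\le f(R)e^{-d(s-1)}$. It remains to show that
\[
\chi(s)=d(s-1)-\frac{d+1}2\log\frac{1+ds^2}{d+1}
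\]
is positive for $s\ge0$, $s\neq1$. We have $\chi(1)=0$ and $\chi'(s)=d(ds-1)(s-1)/(1+ds^2)$. Hence it suffices that $\chi(0)=\frac{d+1}2\log(d+1)-d$ is positive. This quantity increases with $d$, and it is positive for $d=4$ because $\log5>8/5$.

Now let $f$ be a beta prime density with $d/2<\beta\le(d+1)/2$, and suppose that it has a limit shape. By Corollary~\ref{criterion}, this is a centered ball that maximizes $\Omega_f$. Its radius therefore satisfies $R^2=d/(2\beta-d)$.

Assume first that $\beta<(d+1)/2$. Put $k=\alpha\beta$ and $w(x)=(1+|x|^2)^{-k}$. Up to a positive constant, $\Omega_f(RB^d+a)$ is the mean of $w$ over the sphere with center $a$ and radius $R$. This mean equals
\[
w(R)+\frac{|a|^2}{2d}\,\Delta w(R)+o(|a|^2),
\qquad\text{where}\quad
\Delta w(R)=\frac{4kR^2}{(1+R^2)^{k+2}}\Big(1-\frac{2\beta}{d+1}\Big)>0 .
\]
So $RB^d$ is not a maximizer, which is a contradiction.

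Finally, let $\beta=(d+1)/2$. A small rotation of $\R^{d+1}$ induces a projective map $\Pi$ that is defined on $2RB^d$ and moves $RB^d$. Choose a neighborhood $\U$ of $RB^d$, consisting of subsets of $2RB^d$, that is disjoint from $\Pi\,\U$. The map $\Pi$ preserves convex position and, by \eqref{cauchy}, the measure $f\dif x$. Hence $P_N(f)$ lies in $\U$ and in $\Pi\,\U$ with the same probability, which is at most $1/2$. This is again a contradiction.
\end{proof}

For the density in Theorem~\ref{counter}, we show that a slightly curved truncated cone has larger weighted affine surface area than every set with the symmetries of the density.

\begin{proof}[Proof of Theorem~\ref{counter}]
By Corollary~\ref{criterion}, it suffices to show that no maximizer of $\Omega_f$ is invariant both under $t\mapsto-t$ and under all orthogonal maps of $y$. Put
\[
\theta=\frac1{d+1},\qquad m=\frac{d(d-1)}{d+1},\qquad b=\frac{d(d-2)}{d+1}.
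\]
After the substitution $(t,y)\mapsto(2t/\alpha,2dy)$, the weight $f^\alpha$ is proportional to $e^{-2\max\{|t|,\,m(|y|-1)\}}$.

Let $L=\{(t,y)\mid t\in I,\ |y|\le r(t)\}$, where $r$ is a non-negative concave function on an interval $I$. On the lateral boundary, $\kappa=|r''|\,r^{2-d}(1+r'^2)^{-(d+1)/2}$. Hence $\Omega_f(L)$ is a fixed positive multiple of
\[
J(r)=\int_I|r''|^\theta\,G\dif t,\qquad G=r^b\,e^{-2\max\{|t|,Y\}},\qquad Y=m(r-1).
\]
An invariant set with interior points is either of this form with even $r$, or a slab, or $\R^d$. In the last two cases $\Omega_f$ vanishes.

\medskip
\noindent\textit{Even profiles.} Let $r$ be even. Put $Y_+=\max\{Y,0\}$ on $I$ and $Y_+=0$ elsewhere. Since $b\le m$, we have $r^b\le e^{Y_+}$, and so
\begin{equation}\label{G}
G\le e^{Y_+-2\max\{|t|,Y_+\}}\le e^{-\max\{|t|,\,r-1\}}.
\end{equation}
The function $Y_+$ is non-increasing on $[0,\infty)$. Let $\tau=\sup\{t\ge0\mid Y_+(t)\ge t\}$. For $|t|<\tau$ we have $Y_+\ge\tau$, and thus $G\le e^{-\tau}$. For $|t|>\tau$ we have $Y_+\le\tau$, and thus $G\le e^{\tau-2|t|}$. Therefore
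\begin{equation}\label{mass}
\int_IG\dif t\le(2\tau+1)e^{-\tau}\le2e^{-1/2}<1.214 .
\end{equation}

The graph of $r$ has total curvature at most $\pi$. Its part in the rectangle $[-s,s]\times[0,s+1]$ has length at most $4s+2$. By H\"older's inequality with respect to arc length and by \eqref{G},
\[
\int_I|r''|^{1/3}G\dif t\le\pi^{1/3}\Big(\int_0^\infty(4s+2)\,\tfrac32e^{-3s/2}\dif s\Big)^{2/3}=\pi^{1/3}\Big(\frac{14}3\Big)^{2/3}<5 .
\]
Combining this with \eqref{mass} by a second application of H\"older's inequality, we obtain
\begin{equation}\label{even}
J(r)\le5^{3\theta}\cdot1.214^{1-3\theta}\le5^{3/301}\cdot1.214<1.24 .
\end{equation}

\medskip
\noindent\textit{A better profile.} Take $I=[-5,5]$ and $Y(t)=t-t^2/d$. Then $Y\le|t|$ and $|Y|\le1.02\,|t|$. Also $d-2\le m\le d$ and $b/m=1-1/(d-1)$. Using $\log(1+s)\ge s-s^2$ for $|s|\le1/2$, we find
\[
b\log r\ge Y-\frac{|Y|}{d-1}-\frac{Y^2}m\ge t-\frac{t^2+|t|}{140}.
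\]
The integrals of $e^{t-2|t|}$ and $(t^2+|t|)e^{t-2|t|}$ over $\R$ are $4/3$ and $86/27$. Hence
\[
\int_IG\dif t\ge\frac43-e^{-5}-\frac{e^{-15}}3-\frac{86}{27\cdot140}>1.3 .
\]
Moreover, $|r''|^\theta\ge(2/d^2)^{1/(d+1)}>0.96$ for $d\ge300$. So $J(r)>1.248$. By \eqref{even}, no invariant set is a maximizer.
\end{proof}

\begin{thebibliography}{99}

\bibitem{baeta} F.~M. Ba\^eta, \emph{A characterization of functional affine surface areas}, arXiv preprint, December 2025.

\bibitem{barany97} I.~B\'ar\'any, \emph{Affine perimeter and limit shape}, J. Reine Angew. Math. \textbf{484} (1997), 71--84.

\bibitem{barany99} I.~B\'ar\'any, \emph{Sylvester's question: the probability that $n$ points are in convex position}, Ann. Probab. \textbf{27} (1999), 2020--2034.

\bibitem{barany01} I.~B\'ar\'any, \emph{A note on Sylvester's four-point problem}, Studia Sci. Math. Hungar. \textbf{38} (2001), 73--77.

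\bibitem{blw} F.~Besau, M.~Ludwig, and E.~M. Werner, \emph{Weighted floating bodies and polytopal approximation}, Trans. Amer. Math. Soc. \textbf{370} (2018), 7129--7148.

\bibitem{besauwerner} F.~Besau and E.~M. Werner, \emph{The spherical convex floating body}, Adv. Math. \textbf{301} (2016), 867--901.

\bibitem{besauwerner2} F.~Besau and E.~M. Werner, \emph{Floating bodies and duality in spaces of constant curvature}, arXiv preprint.

\bibitem{ellipsoids} \emph{Ellipsoids maximize the probability of convex position}, arXiv:2612.50847.

\bibitem{ghsw} O.~Giladi, H.~Huang, C.~Sch\"utt, and E.~M. Werner, \emph{Constrained convex bodies with extremal affine surface areas}, J. Funct. Anal. \textbf{279} (2020), 108531.

\bibitem{gusakova} A.~Gusakova and Z.~Kabluchko, \emph{Sylvester's problem for beta-type distributions}, arXiv preprint.

\bibitem{izzo} Z.~Izzo, \emph{Asymptotic properties of random polytopes}, SPUR final paper, MIT, 2015.

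\bibitem{ludwigreitzner} M.~Ludwig and M.~Reitzner, \emph{A characterization of affine surface area}, Adv. Math. \textbf{147} (1999), 138--172.

\bibitem{lutwak} E.~Lutwak, \emph{Extended affine surface area}, Adv. Math. \textbf{85} (1991), 39--68.

\bibitem{morin} L.~Morin, \emph{Probability that $n$ points are in convex position in a general convex polygon: asymptotic results}, arXiv:2410.11706.

\bibitem{rockafellar} R.~T. Rockafellar and R.~J.-B. Wets, \emph{Variational analysis}, Springer, 1998.

\bibitem{schneider} R.~Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, second ed., Cambridge University Press, 2014.

\bibitem{vershik} A.~Vershik and O.~Zeitouni, \emph{Large deviations in the geometry of convex lattice polygons}, Israel J. Math. \textbf{109} (1999), 13--27.

\end{thebibliography}

\appendix

\section{Appendix}\label{appendix}

We define the constant $c$ by means of configurations near a paraboloid and then prove Propositions~\ref{upper} and~\ref{lower}. Points of $\R^d$ are now written as $(x,t)\in\R^n\times\R$.

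\subsection{The Paraboloid}

Let $q(x)=|x|^2/2$ and $Q=[-\frac12,\frac12]^n$. For $A\subset\R^n$ and $\eps>0$, let $\PP_\eps(A)$ be the family of finite sets $X\subset A\times\R$ with the following property. Each $(x,t)\in X$ satisfies $t\ge q(x)-\eps$ and lies on the graph of an affine function $\ell\le q+\eps$, while all other points of $X$ lie strictly above that graph. This family is contained in $\X$, is closed under taking subsets, and increases with $\eps$. Put
\begin{equation}\label{defc}
c_\eps(A)=\limsup_{\lambda\to\infty}\lambda^{-\alpha}\log Z_\lambda(\PP_\eps(A)),\qquad c=\inf_{\eps>0}c_\eps(Q).
\end{equation}
By \eqref{crude}, $c$ is finite.

\begin{lema}\label{cap}
Let $\ell$ be affine, with $\ell(x)\ge q(x)-\eps$ and $\ell\le q+\eps$ on $\R^n$. Then
\[
\ell(y)\le q(y)-\tfrac72\eps\qquad\text{whenever }|y-x|\ge5\sqrt\eps .
\]
If $\eps<1/4$ and $\ell(x)\ge q(x)-\eps$, then $\ell\le q+\eps$ holds on $\R^n$ as soon as it holds on $x+B^n$.
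\end{lema}

\begin{proof}
Write $\ell(y)-q(y)=M-|y-p|^2/2$. Under the first hypothesis, $M\le\eps$ and $|p-x|\le2\sqrt\eps$. So $|y-p|\ge3\sqrt\eps$, which gives the estimate. For the second statement, suppose that $|p-x|>1$. A unit step from $x$ towards $p$ then increases $\ell-q$ by at least $1/2>2\eps$, which is impossible. Hence $\ell-q$ attains its maximum in $x+B^n$.
\end{proof}

\begin{lema}\label{replicate}
For every $\eps>0$,
\begin{equation}\label{liminf}
\liminf_{\lambda\to\infty}\lambda^{-\alpha}\log Z_\lambda(\PP_\eps(Q))\ge c .
\end{equation}
For every convex body $A\subset\R^n$,
\begin{equation}\label{bodies}
\lim_{\eps\to0}c_\eps(A+\eps B^n)\le c\,V_n(A).
\end{equation}
\end{lema}

\begin{proof}
The affine map $(x,t)\mapsto(y+rx,\ q(y)+r\langle y,x\rangle+r^2t)$ preserves the graph of $q$ and has determinant $r^{d+1}$. Hence
\begin{equation}\label{scaling}
Z_\lambda\big(\PP_{r^2\delta}(y+rA)\big)=Z_{\lambda r^{d+1}}(\PP_\delta(A)).
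\end{equation}

Fix $\delta,\mu>0$ and define $r$ by $\lambda r^{d+1}=\mu$, so that $\lambda^\alpha=\mu^\alpha r^{-n}$. The cube $Q$ contains $\lfloor1/(r+5r\sqrt\delta)\rfloor^n$ translates of $rQ$ at mutual distances at least $5r\sqrt\delta$. Over each of them, choose a member of the corresponding family $\PP_{r^2\delta}$. By Lemma~\ref{cap}, the union belongs to $\PP_{r^2\delta}(Q)$, and hence to $\PP_\eps(Q)$ for large $\lambda$. By \eqref{scaling}, the left-hand side of \eqref{liminf} is thus at least
\[
(1+5\sqrt\delta)^{-n}\mu^{-\alpha}\log Z_\mu(\PP_\delta(Q)).
\]
Taking the upper limit as $\mu\to\infty$ and letting $\delta\to0$ proves \eqref{liminf}.

For \eqref{bodies}, cover a neighborhood of $A$ by $k$ translates of $rQ$, with $kr^n$ close to $V_n(A)$. By \eqref{subadd} and \eqref{scaling}, we have $c_\eps(A+\eps B^n)\le kr^nc_{\eps/r^2}(Q)$ for small $\eps$.
\end{proof}

We apply Lemma~\ref{replicate} through the following change of coordinates. Let $u$ define a chart and be twice differentiable at $x_0$, with tangent affine function $\ell_0$ and positive definite Hessian $H$. Put $T=H^{1/2}$ and
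\[
\Theta_r(x,t)=\big(r^{-1}T(x-x_0),\ r^{-2}(t-\ell_0(x))\big).
\]
Then $\Theta_r$ maps the graph of $u$ to the graph of a convex function $u_r$, and $u_r\to q$ uniformly on compact sets as $r\to0$. Moreover,
\begin{equation}\label{jacobian}
(\det\Theta_r)^{-\alpha}=(\det H)^{1/(d+1)}\,V_n(rT^{-1}Q).
\end{equation}

\subsection{Proof of Proposition~\ref{upper}}

Fix $L\in\CC$. For a compact set $A\subset\R^d$, define
\[
\psi_f(A)=\inf_{G,\,\U}\ \limsup_{\lambda\to\infty}\lambda^{-\alpha}\log Z_{\lambda f}(\X(\U)|G),
\]
where $G\supset A$ and $\U\ni L$ are open. Let $\psi_1$ be the same quantity with $f$ replaced by $1$. These set functions are monotone and, by \eqref{subadd}, finitely subadditive. For every parallelepiped $P\supset A$, they satisfy
\begin{equation}\label{psi}
\psi_f(A)=\psi_f(A\cap\bd L),\qquad\psi_f(A)\le(\max\nolimits_Af)^\alpha\,\psi_1(A),\qquad\psi_1(A)\le C_dV_d(P)^\alpha .
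\end{equation}
The first relation holds because a compact set disjoint from $\bd L$ contains no vertex of a polytope sufficiently close to $L$. The other two follow from the upper semicontinuity of $f$ and from \eqref{crude}.

\begin{lema}\label{chart}
If $L$ has interior points and $A$ is a compact subset of a chart, then $\psi_1(A)\le c\,\Omega(L;A)$.
\end{lema}

\begin{proof}
For a compact set $D$ in the domain of the chart, let $\psi(D)$ be the value of $\psi_1$ on the graph of $u$ over $D$. Let $E$ be the projection of $A$, and let $E_r$ be the union of those closed cubes of a grid of side $r$ that meet $E$. On each such cube $D$ put $g_r=r^{-n}\psi(D)$, and put $g_r=0$ outside $E_r$. Then
\begin{equation}\label{integral}
\psi_1(A)\le\int g_r\dif x .
\end{equation}

We first show that the functions $g_r$ are uniformly integrable for small $r$. Let $v\ge0$ be the difference between $u$ and a supporting affine function at the center $z$ of $D$. The mean $\bar v(s)$ of $v$ over the sphere of radius $s$ about $z$ is convex and non-decreasing, and $\bar v(0)=0$. Take $s=\sqrt n\,r$. The sub-mean value property and the divergence theorem give
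\[
\max_Dv\le2^n\bar v(s)\le2^ns\,\bar v'(s+)\le Cr^{2-n}\,\Delta u(z+sB^n),
\]
where $\Delta u$ is the distributional Laplacian, a locally finite measure. The graph over $D$ lies in a parallelepiped of volume $r^n\max_Dv$. By \eqref{psi}, we have $g_r^{1/\alpha}\le Cr^{-n}\Delta u(z+sB^n)$ on $D$. The balls $z+sB^n$ have bounded overlap, so $g_r$ is bounded in $L^{1/\alpha}$. Since $1/\alpha>1$, this proves uniform integrability.

Next, let $u$ be twice differentiable at $x_0\in E$, with Hessian $H$. We claim that the cubes $D$ of side $r$ containing $x_0$ satisfy
\begin{equation}\label{pointwise}
\limsup_{r\to0}r^{-n}\psi(D)\le c\,(\det H)^{1/(d+1)} .
\end{equation}

Suppose that $H$ is positive definite and fix $0<\eps<1/8$. In the coordinates $\Theta_r$, the cube $D$ becomes a translate $D'$ of $TQ$ containing the origin. For small $r$, we have $|u_r-q|\le\eps$ on $D'+2B^n$, and the graph of $u_r+\eps$ over this set lies in $\interior\Theta_rL$. Choose $\U$ so that this graph lies in $\interior\Theta_rK$ for every $K\in\U$. Choose $G$ so that
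\[
\Theta_rG=\{(x,t)\mid x\in\interior(D'+\eps B^n),\ |t-u_r(x)|<\eps\}.
\]
Let $K\in\U$ be a polytope and let $(x,t)\in\Theta_rG$ be a vertex of $\Theta_rK$. An interior point of $\Theta_rK$ lies directly above $(x,t)$. So a hyperplane exposing this vertex is the graph of an affine function $\ell$, and $\Theta_rK$ lies above it. In particular, $\ell\le u_r+\eps\le q+2\eps$ on $x+B^n$. By Lemma~\ref{cap}, $\Theta_r$ maps $\X(\U)|G$ into $\PP_{2\eps}(D'+\eps B^n)$. Hence
\[
\psi(D)\le(\det\Theta_r)^{-\alpha}c_{2\eps}(TQ+\eps B^n),
\]
and \eqref{pointwise} follows from \eqref{bodies} and \eqref{jacobian}.

Suppose instead that $H$ is singular, and fix $0<s<1$. Cover $D$ by $O(s^{1-n})$ boxes with one side of length $r$ along a null direction of $H$ and all other sides of length $sr$. For small $r$, the function $u$ differs on each box from an affine function by $O(s^2r^2)$. By \eqref{psi},
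\[
\psi(D)=O\big(s^{1-n}(s^{n+1}r^{n+2})^\alpha\big)=O\big(s^{2/(d+1)}r^n\big),
\]
with constants independent of $s$. Letting $s\to0$ proves \eqref{pointwise} in this case too.

Outside $E$, the functions $g_r$ eventually vanish at each point. The lemma now follows from \eqref{integral}, \eqref{pointwise} and Fatou's lemma for uniformly integrable sequences.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{upper}]
By \eqref{subadd} and \eqref{tail}, it suffices to show that $\psi_f([-\rho,\rho]^d)\le c\,\Omega_f(L)$ for every $\rho$. If $L$ has no interior points, then $L\cap[-\rho,\rho]^d$ lies in parallelepipeds of arbitrarily small volume, and the left-hand side vanishes by \eqref{psi}.

Otherwise, cut $[-\rho,\rho]^d\cap\bd L$ into compact pieces $A_i$ by a cubical grid in $\R^d$. Choose the grid so fine that each piece lies in a chart, and translate it so that its hyperplanes are null sets for $\Omega(L;\cdot)$. By \eqref{psi} and Lemma~\ref{chart},
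\[
\psi_f([-\rho,\rho]^d)\le c\sum_i(\max\nolimits_{A_i}f)^\alpha\,\Omega(L;A_i).
\]
Since $f$ is bounded and upper semicontinuous, the upper limit of the right-hand side as the mesh tends to zero is at most $c\,\Omega_f(L)$.
\end{proof}

\subsection{Proof of Proposition~\ref{lower}}

We may assume that $L$ has interior points. Let $S_f$ be the set of points at which $f$ is positive and continuous. We first prove that
\begin{equation}\label{continuity}
\liminf_{\lambda\to\infty}\lambda^{-\alpha}\log Z_{\lambda f}(\X(\U))\ge c\int_{S_f}f^\alpha\dif\Omega(L;\cdot).
\end{equation}
By exhausting a countable dense subset of $\interior L$, we find a finite set $F\subset\interior L$ such that every closed convex set between $\conv F$ and $L$ belongs to $\U$. Fix $0<\eps<1$.

Work in a chart, and consider a point $x_0$ at which $u$ has a positive definite Hessian and $(x_0,u(x_0))\in S_f$. Assume also that $x_0$ is a Lebesgue point of $f(x,u(x))^\alpha(\det \mathrm D^2u(x))^{1/(d+1)}$. Put $Q'=(1+10\sqrt\eps)Q$ and
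\[
W=\Theta_r^{-1}\{(x,t)\mid x\in Q',\ u_r(x)\le t\le u_r(x)+4\eps\}.
\]
For small $r$, we have $|u_r-q|\le\eps$ on $Q'$ and $W\subset L\setminus F$. Let $\mathcal A_W$ be the family obtained from $\PP_\eps(Q)$ by raising all points by $2\eps$ and applying $\Theta_r^{-1}$. Its members are subsets of $W$. By \eqref{liminf}, \eqref{jacobian} and the choice of $x_0$, all sufficiently small $r$ satisfy
\begin{equation}\label{piece}
\liminf_{\lambda\to\infty}\lambda^{-\alpha}\log Z_{\lambda f}(\mathcal A_W)
\ge c\Big(\frac{\inf_Wf}{\det\Theta_r}\Big)^\alpha
\ge\frac{c\,(1-\eps)}{(1+10\sqrt\eps)^n}\int_Wf^\alpha\dif\Omega(L;\cdot).
\end{equation}

Let $X\in\mathcal A_W$ and $(x,t)\in\Theta_rX$. This point lies on the graph of $\ell+2\eps$, where $\ell$ comes from the definition of $\PP_\eps(Q)$, and the other points of $\Theta_rX$ lie strictly above that graph. Consider the cap of $\Theta_rL$ on or below the graph. It is convex and contains $(x,t)$. On the sphere $|y-x|=5\sqrt\eps$, Lemma~\ref{cap} gives $\ell+2\eps\le q-\frac32\eps<u_r$. So the cap lies over the ball bounded by this sphere. There, $\ell+2\eps\le u_r+4\eps$, and hence the cap is contained in $\Theta_rW$. Consequently, a hyperplane through the given point of $X$ has all other points of $X$, and all of $L\setminus W$, strictly on one side.

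Now let $W_1,\dots,W_k$ be pairwise disjoint sets of this kind, and let $X_i\in\mathcal A_{W_i}$. By the preceding paragraph, every point of $X_1\cup\dots\cup X_k$ is a vertex of $\conv(F\cup X_1\cup\dots\cup X_k)$. This polytope belongs to $\U$. Therefore
\begin{equation}\label{product}
Z_{\lambda f}(\X(\U))\ge\prod_{i=1}^kZ_{\lambda f}(\mathcal A_{W_i}).
\end{equation}

It remains to choose the sets $W_i$. Up to a null set, any bounded part of $\bd L$ is covered by finitely many disjoint open cubes in $\R^d$, each meeting $\bd L$ inside a chart. Within one cube, consider the points $x_0$ as above for which $H$ and $H^{-1}$ have norm at most $M$, and the sets $W$ contained in that cube. Their projections $x_0+rT^{-1}Q'$ form a Vitali covering of these points by sets of bounded eccentricity. By Vitali's theorem, finitely many disjoint projections cover the points up to a set of arbitrarily small measure. We apply \eqref{piece} and \eqref{product} to the corresponding sets $W_i$ from all cubes. Letting $M\to\infty$, exhausting $\bd L$, and letting $\eps\to0$ proves \eqref{continuity}.

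For continuous $f$, this is the assertion. If $f$ is log-concave, place the origin in the interior of its support. For $s<1$ close to $1$, we have $sL\in\U$. Moreover, $f(z)>0$ implies $sz\in S_f$ and $f(sz)\ge f(z)^sf(0)^{1-s}$. Applying \eqref{continuity} to $sL$ gives the lower bound
\[
c\,s^{d\alpha}f(0)^{\alpha(1-s)}\int_{\bd L}f^{\alpha s}\dif\Omega(L;\cdot).
\]
Letting $s\to1$ and using Fatou's lemma completes the proof. \qed

\end{document}
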